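\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\D{\mathbb{D}}
\def\E{\mathcal{E}}
\def\supp{\operatorname{supp}}
\def\dive{\operatorname{div}}
\def\Id{\operatorname{Id}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Conserved quantities and the relaxation of ideal MHD in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 76W05, 76B03}
\keywords{Ideal magnetohydrodynamics, Tartar framework, mean-square magnetic potential, convex integration, reconnection}

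\begin{abstract}
Faraco and Lindberg proved that subsolutions of ideal 2D MHD in the energy space conserve the mean-square magnetic potential. We find the sharp form of this theorem: a magnetic field is a strong $L^2$ limit of magnetic fields of weak solutions if and only if the distribution of its stream function does not depend on time. We also compute the $\Lambda$-convex hull and show that it is the relaxation of 2D MHD: every square integrable subsolution is a weak limit of weak solutions. Finally, every $L^2$ Cauchy datum has a global weak solution in the energy space, and the magnetic field is never unique unless it vanishes.
\end{abstract}
\maketitle

\section{Introduction}
Ideal magnetohydrodynamics (MHD) describes an inviscid, perfectly conducting fluid together with the magnetic field that it carries. On the torus $\T^2=\R^2/\Z^2$ the velocity $u$, the magnetic field $b$ and the total pressure $\Pi$ satisfy
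\begin{align}
&\partial_t u+\dive(u\otimes u-b\otimes b)+\nabla\Pi=0, \label{mom}\\
&\partial_t b+\dive(b\otimes u-u\otimes b)=0, \label{ind}\\
&\dive u=\dive b=0,\qquad \textstyle\int_{\T^2}u\,dx=\int_{\T^2}b\,dx=0. \label{div}
\end{align}
We write $L^2_\sigma$ for the space of divergence-free fields in $L^2(\T^2;\R^2)$ with zero mean, and $\norm{\cdot}_p$ for $L^p$ norms in the space variable. A \emph{weak solution} on a time interval $I$ is a distributional solution with $u,b\in L^2_{loc}(I;L^2_\sigma)$ and $\Pi\in L^1_{loc}$. The \emph{energy space} $C_w(I;L^2_\sigma)$ consists of bounded, weakly continuous curves. The \emph{stream function} of $b\in L^2_\sigma$ is the function $\Psi\in W^{1,2}(\T^2)$ with zero mean and $b=\nabla^\perp\Psi=(-\partial_2\Psi,\partial_1\Psi)$. The \emph{distribution} of a function is the image of Lebesgue measure under it, and functions with the same distribution are \emph{equimeasurable}.

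The Tartar framework, brought to fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DLS09}, splits \eqref{mom}--\eqref{ind} into the linear equations
\begin{equation}\label{lin}
\partial_tu+\dive S=0,\qquad \partial_tb+\dive A=0,
\end{equation}
with $S$ symmetric and $A$ antisymmetric, and a pointwise constraint $(u,b,S,A)\in K$. A \emph{subsolution} is a solution of \eqref{div}--\eqref{lin}, with $u,b\in L^2_{loc}$ and $S,A\in L^1_{loc}$, whose values lie in the $\Lambda$-convex hull $K^\Lambda$. In \S\ref{s:hull} we recall the definitions and show that $K^\Lambda=\{A=b\otimes u-u\otimes b\}$. We therefore write subsolutions as triples $(u,b,S)$ that satisfy \eqref{ind}, \eqref{div} and $\partial_tu+\dive S=0$.

Faraco and Lindberg \cite[Theorem 1.1]{FL} proved that subsolutions in the energy space conserve the mean-square magnetic potential $\int\abs{\Psi}^2dx$. This extended a result of \cite{CKS}; see \cite{FLS21} for another proof and \cite{FL20} for ideal limits. They asked for the hull, whether it is the relaxation of MHD, and whether Cauchy data determine $b$ uniquely in the 2D energy space. Since then many flexibility results have been obtained in 3D \cite{BBV,FLS21,FLS24,EPP,DFLM}, up to the Onsager exponent \cite{GS}. In 2D the closest result is due to Miao, Nie and Ye \cite{MNY25}. They constructed non-unique, dissipative $C^{1/5-}$ solutions with $b\not\equiv0$ by keeping the Reynolds stress and the convex integration away from the support of $b$. According to \cite{MNY26}, this was the only convex integration result for 2D MHD.

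Our main theorem identifies all the restrictions that 2D MHD places on the magnetic field, up to closure in $L^2$.

\begin{thm}\label{main}
Let $b\in L^2(0,T;L^2_\sigma)$ have stream function $\Psi$. The following conditions are equivalent.
\begin{enumerate}[\upshape(i)]
\item Outside a null set of times, the functions $\Psi(\cdot,t)$ are all equimeasurable.
\item $b$ is a strong limit in $L^2(\T^2\times]0,T[)$ of magnetic fields of subsolutions.
\item $b$ is a strong limit in $L^2(\T^2\times]0,T[)$ of magnetic fields of weak solutions that lie in $C([0,T];L^2_\sigma)$ and have constant total energy.
\end{enumerate}
\end{thm}

The implication (ii)$\Rightarrow$(i) contains \cite[Theorem 1.1]{FL} and needs only space-time square integrability. It is a simple instance of renormalisation \cite{DL}, and the substance of the theorem is the converse. The energies of the solutions in (iii) cannot in general stay bounded, since (i) allows $\Psi$ to jump in time. Limits with bounded velocities are the subject of the next result, which shows that $K^\Lambda$ is the relaxation of 2D MHD.

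\begin{thm}\label{relax}
Let $u,b\in L^2(0,T;L^2_\sigma)$ and let $S\in L^1(\T^2\times]0,T[)$ be symmetric. Then $(u,b,S)$ is a subsolution if and only if there are weak solutions $(u_j,b_j,\Pi_j)$ such that
\[u_j\rightharpoonup u,\quad b_j\rightharpoonup b\quad\text{in }L^2,\qquad u_j\otimes u_j-b_j\otimes b_j+\Pi_j\Id\to S\quad\text{in }\mathcal D'.\]
In this case one can also arrange that $b_j\to b$ strongly in $L^2$, that $(u_j,b_j)=(u,b)$ outside a set of measure at most $1/j$, and that $(u_j,b_j)$ has the same Cauchy data as $(u,b)$.
\end{thm}

No smoothness is assumed here. This matters because \eqref{ind} is nonlinear, so subsolutions cannot be mollified. We call a subsolution \emph{continuous} if it belongs to $C(I;L^2_\sigma\times L^2_\sigma\times L^1)$. For any subsolution we let $R$ be the trace-free part of $S-u\otimes u+b\otimes b$, and we set
\begin{equation}\label{E}
\E(t)=\norm{u(t)}_2^2+\norm{b(t)}_2^2+4\norm{R(t)}_1,
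\end{equation}
where matrices carry the operator norm.

\begin{thm}\label{cont}
Let $(u,b,S)$ be a continuous subsolution on an open interval $I$, and let $e,\epsilon\in C(I)$ satisfy $e>\E$ and $\epsilon>0$. Then there is a weak solution with $u',b'\in C(I;L^2_\sigma)$ such that at every $t\in I$
\[\norm{u'}_2^2+\norm{b'}_2^2=e,\qquad \norm{u'-u}_1+\norm{b'-b}_2\le\epsilon,\qquad\norm{\Pi'}_1\le C(e+\norm{S}_1).\]
\end{thm}

We then answer the uniqueness question negatively for every datum with $b_0\ne0$. For the Euler equations, existence for all $L^2$ data is due to Wiedemann \cite{Wie}. The \emph{terraced} functions in part (b) form a dense class, described in Definition \ref{terr}.

\begin{thm}\label{cauchy}
Let $u_0,b_0,u_1,b_1\in L^2_\sigma$ and $T>0$.
\begin{enumerate}[\upshape(a)]
\item There is a weak solution in $C_w([0,\infty[;L^2_\sigma)$ with Cauchy data $(u_0,b_0)$. If $b_0\neq0$, there are infinitely many, with pairwise different magnetic fields.
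\item If the stream functions of $b_0$ and $b_1$ are terraced and equimeasurable, there is a weak solution in $C_w([0,T];L^2_\sigma)$ that equals $(u_0,b_0)$ at time $0$ and $(u_1,b_1)$ at time $T$.
\end{enumerate}
\end{thm}

\begin{cor}\label{inv}
A norm-continuous functional $\mathcal F\colon L^2_\sigma\times L^2_\sigma\to\R$ is conserved by all weak solutions in the energy space if and only if $\mathcal F(u,b)$ depends only on the distribution of the stream function of $b$.
\end{cor}

To prove Theorems \ref{relax} and \ref{cont} we keep \eqref{ind} exact by pushing the fields forward under area-preserving maps. This idea comes from the 3D work of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}; see also \cite{GS,MS}. In 3D one can use waves of any polarisation whose wave vector is orthogonal to $b$, and in 2D one cannot. We use instead a thin elliptical vortex ring, which exactly cancels a constant stress in its interior. The ring turns back and forth so quickly that it hardly stretches the magnetic field. Concentrated building blocks go back to \cite{BV}, and compactly supported vortices are used in \cite{BCK}.

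For Theorem \ref{main} we also have to change the topology of the field lines. We do so with a bounded velocity, by moving a bundle of field lines across the branch point of a double cover with constant Jacobian. The resulting flow resembles Petschek's model of reconnection \cite{Pet}.

Some questions remain open. We do not know whether Theorem \ref{cauchy}(b) holds for \emph{all} equimeasurable pairs in $W^{1,2}$. For subsolutions that are only weakly continuous in time, our approximating solutions are only known to be square integrable in space-time. We also obtain no $L^\infty$ bounds, and so say nothing about the hulls of the normalised sets $K_{r,s}$ of \cite{FL}.

\section{Background}
This section collects the conservation law, three inverses of the divergence and two changes of variables. We use the convention $(\dive M)_i=\partial_jM_{ij}$.

\subsection{Stream functions and conserved quantities}
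\begin{lem}\label{rigid}
For $u,b\in L^2(0,T;L^2_\sigma)$, equation \eqref{ind} is equivalent to
\begin{equation}\label{transp}
\partial_t\Psi+u\cdot\nabla\Psi=0.
\end{equation}
If it holds, then $\Psi$ has a representative in $C([0,T];L^1)$, and the functions $\Psi(\cdot,t)$ are equimeasurable. The set of solutions $(u,b)$ is sequentially weakly closed in $L^2$.
\end{lem}

\begin{proof}
The left-hand side of \eqref{ind} is $\nabla^\perp(\partial_t\Psi+u\cdot\nabla\Psi)$, and both terms in the bracket have zero spatial mean. This gives the equivalence. By \eqref{transp}, $\Psi\in W^{1,1}(\T^2\times]0,T[)$. If $\beta\in C^1(\R)$ has bounded derivative, then $\beta(\Psi)\in W^{1,2}(\T^2)$ for a.e.\ $t$, and the chain rule gives
\[\frac{d}{dt}\int\beta(\Psi)\,dx=-\int u\cdot\nabla\beta(\Psi)\,dx=0.\]
Hence the distribution is constant. The last claim is proved as in \cite{FL}. Along a weakly convergent sequence, $\Psi_j$ is bounded in $L^2_tW^{1,2}_x$ and $\partial_t\Psi_j$ in $L^1$. So $\Psi_j\to\Psi$ in $L^2$ by the Aubin--Lions--Simon lemma \cite{Sim}, and $u_j\Psi_j\rightharpoonup u\Psi$.
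\end{proof}

\subsection{Inverses of the divergence}
For $v\in L^2_\sigma$ the field $\mathcal Tv=D\Delta^{-1}v+(D\Delta^{-1}v)^T$ is symmetric, $\dive\mathcal Tv=v$ and $\norm{\mathcal Tv}_2\le C\norm{v}_2$. For a vector field $F$, direct differentiation gives
\begin{equation}\label{M}
\nabla^\perp\dive F=\dive\mathcal MF,\qquad
\mathcal MF=\begin{bmatrix}-2\partial_2F_1&\partial_1F_1-\partial_2F_2\\ \partial_1F_1-\partial_2F_2&2\partial_1F_2\end{bmatrix}.
\end{equation}

Let $\D$ be the unit disc, and extend functions on $\D$ by zero. Bogovski\u{\i}'s linear operator $\mathcal B$ satisfies $\dive\mathcal Bf=f$ in $\R^2$ and $\supp\mathcal Bf\subset\overline\D$ for $f\in L^1(\D)$ with zero mean. Its kernel is $O(\abs{y-y'}^{-1})$, so it is bounded from $L^1$ to $L^{3/2}$. It is also bounded from $L^{3/2}$ to $W^{1,3/2}(\R^2)$; see \cite[\S III.3]{Gal}. The following consequence is of the same kind as the operator in \cite{IO}.

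\begin{lem}\label{anti}
There are linear operators $\mathcal G$ and $\mathcal A$, whose values are symmetric matrix fields supported in $\overline\D$, with these properties.
\begin{enumerate}[\upshape(a)]
\item If $g\in L^{3/2}(\D)$ and $\int g=0$, then $\dive\mathcal Gg=\nabla^\perp g$ and $\norm{\mathcal Gg}_1\le C\norm{g}_{3/2}$.
\item If $f\in L^1(\D;\R^2)$, $\int f=0$ and $\int y^\perp\cdot f=0$, then $\dive\mathcal Af=f$ and $\norm{\mathcal Af}_1\le C\norm{f}_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\mathcal G=\mathcal M\mathcal B$. For (b), let $N$ have the rows $\mathcal Bf_1,\mathcal Bf_2$ and set $g=(N_{21}-N_{12})/2$. Then $f=\dive N^{sym}+\nabla^\perp g$ and $2\int g=-\int y^\perp\cdot f=0$. Take $\mathcal Af=N^{sym}+\mathcal Gg$.
\end{proof}

\subsection{Changes of variables}
If $(u,b,S)$ is a continuous subsolution and $\tau$ is any smooth map into its time interval, then
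\begin{equation}\label{time}
\big(\tau'\,u\circ\tau,\ \ b\circ\tau,\ \ (\tau')^2\,S\circ\tau-\tau''\,\mathcal Tu\circ\tau\big)
\end{equation}
is again a continuous subsolution.

Next let $\phi=\phi_t$ be a smooth family of area-preserving diffeomorphisms. Write $w=\partial_t\phi\circ\phi^{-1}$ and $\phi_*v=(D\phi\,v)\circ\phi^{-1}$. The push-forward $\phi_*$ preserves divergence-free fields.

\begin{lem}\label{push}
Let $u,b\in L^2_{loc}$ be divergence-free and $S\in L^1_{loc}$. If $(u,b)$ solves \eqref{ind}, so does $(w+\phi_*u,\phi_*b)$. If $\partial_tu+\dive S=0$, then $\partial_t\phi_*u+\dive S^\phi=f$, where
\begin{align*}
S^\phi\circ\phi&=D\phi\,S\,D\phi^T+\partial_t\phi\otimes D\phi\,u+D\phi\,u\otimes\partial_t\phi,\\
f\circ\phi&=2(u\cdot\nabla)\partial_t\phi+S_{ij}\partial_i\partial_j\phi.
\end{align*}
\end{lem}

\begin{proof}
Let $F(t,x)=(t,\phi_t(x))$, and let $Y\in L^1_{loc}$ be a $3\times3$ matrix field with $\dive_{t,x}Y=0$. Testing this equation with $DF^T(\zeta\circ F)$ gives
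\[\dive_{t,x}\big[(DF\,Y\,DF^T)\circ F^{-1}\big]=(Y_{\alpha\beta}\partial_\alpha\partial_\beta F)\circ F^{-1}.\]
For the first claim take $Y=(0,b)\otimes(1,u)-(1,u)\otimes(0,b)$; the right-hand side then vanishes by antisymmetry. For the second take $Y=\left[\begin{smallmatrix}0&u^T\\u&S\end{smallmatrix}\right]$.
\end{proof}

\section{The $\Lambda$-convex hull}\label{s:hull}
We follow the definitions of \cite{FL}. The set $K$ consists of the points $(u,b,S,A)$ with $A=b\otimes u-u\otimes b$ and $S=u\otimes u-b\otimes b+\Pi\Id$ for some $\Pi\in\R$. The cone $\Lambda$ consists of the points for which some $\xi\in\R^2\setminus\{0\}$ and $c\in\R$ satisfy
\[u\cdot\xi=b\cdot\xi=0,\qquad S\xi+cu=0,\qquad A\xi+cb=0.\]
A function is $\Lambda$-convex if it is convex on all lines with direction in $\Lambda$. The hull $K^\Lambda$ is the set where every $\Lambda$-convex function with $f|_K\le0$ is nonpositive.

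\begin{prop}
$K^\Lambda=\{(u,b,S,A)\colon A=b\otimes u-u\otimes b\}$.
\end{prop}

\begin{proof}
The inclusion $\subset$ is \cite[Corollary 4.2]{FL}. Conversely, let $A=b\otimes u-u\otimes b$.

Suppose first that $b$ is a multiple of a unit eigenvector $e$ of $S-u\otimes u$. Then $S=u\otimes u-b\otimes b+(p^2-q^2)\,e\otimes e+\Pi\Id$ for some $p,q,\Pi\in\R$. Our point is the midpoint of the two points of $K$ with velocities $u\pm pe$, magnetic fields $b\pm qe$ and pressure $\Pi$. Their difference lies in $\Lambda$, with $\xi=e^\perp$ and $c=-u\cdot\xi$.

In general write $b=(b^++b^-)/2$, where $b^\pm$ lie on two orthogonal eigenlines of $S-u\otimes u$. The points $(u,b^\pm,S,b^\pm\otimes u-u\otimes b^\pm)$ belong to $K^\Lambda$ by the first case. Their difference lies in $\Lambda$, with $\xi\perp b^+-b^-$ and $c=-u\cdot\xi$.
\end{proof}

\section{Proofs of Theorems \ref{relax} and \ref{cont}}
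We build the perturbation on one cell in \S\ref{s:ring}, fill space-time with cells in \S\ref{s:step} and iterate in \S\ref{s:iter}.

\subsection{An elliptical vortex ring}\label{s:ring}
Fix $\kappa\in C_c^\infty(]0,1[)$ with $\abs{\kappa'}\le1$ everywhere and $\kappa'=1$ on $[1/8,3/8]$. Given $r>0$ and a small $\mu\in\,]0,1/2[$, a \emph{cell} is a set $Z=Q\times J$, where $Q$ is an open square with side $r$ and centre $x_Z$, and $J=\,]t_Z,t_Z+r\mu^{5/4}[$.

\begin{lem}\label{ring}
Let $M$ be a constant symmetric matrix with eigenvalues $0\le\lambda_1\le\lambda_2\le\min\{3\lambda_1,m\}$. Let $(u,b,S)$ be a subsolution and $\bar u,\bar b,\bar S$ constants, with $\bar S$ symmetric. Then there is a subsolution
\[(u+w+v,\ \ b+h,\ \ S+w\otimes w-\Theta M+\Sigma),\]
continuous if $(u,b,S)$ is, where $w,v,h,\Theta,\Sigma$ have compact support in $Z$. For a.e.\ $t\in J$ (every $t$ in the continuous case), with norms taken over $Q$, the following hold.
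\begin{enumerate}[\upshape(a)]
\item $0\le\Theta\le1$ and $\int_Q(w\otimes w-\Theta M)\,dx=0$. If $(t-t_Z)/\abs{J}\in[1/8,3/8]$, then $\Theta=1$ on a set of area at least $\pi r^2/72$.
\item $w,v,h$ vanish outside a fixed set $E\subset Q$ with $\abs{E}\le\mu r^2$.
\item We have
\begin{align*}
\norm{v}_2&\le C_m\mu^{1/4}\norm{\bar u}_2+C_{m,\mu}\norm{u-\bar u}_2,\\
\norm{h}_2&\le C_m\mu^{1/4}\|\bar b\|_2+C_{m,\mu}\|b-\bar b\|_2,\\
\norm{\Sigma}_1&\le C_m\mu^{1/6}\norm{1+\abs{\bar u}}_1+C_{m,\mu}\big(\norm{u-\bar u}_1+\|S-\bar S\|_1\big).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
Write $M=a^2L^2$, where $a=3\sqrt{\lambda_2}$ and $L$ is symmetric, with larger eigenvalue $1/3$ and smaller eigenvalue at least $1/6$. The equations for a subsolution are invariant under
\[x=x_Z+rLy,\qquad t=t_Z+rs,\qquad (u,b,S)=(L\hat u,L\hat b,L\hat SL).\]
We work in the new variables and drop the hats. The image of $Q$ now contains $\overline\D$, the matrix $M$ is $a^2\Id$, and $0<s<1/\omega$ with $\omega=\mu^{-5/4}$.

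\emph{The vortex.} Use polar coordinates $(\varrho,\theta)$ in $y$. Fix $0\ne n_0\in C_c^\infty(]0,1[)$ and set
\[n(\varrho)=c_\mu\mu^{1/2}n_0\Big(\frac{1-\varrho}{\mu}\Big),\qquad V=n'+\frac{2n}{\varrho},\qquad p(\varrho)=\int_\varrho^\infty V(\varrho')^2\,\frac{d\varrho'}{\varrho'}.\]
We choose $c_\mu$ so that $p=1$ for $\varrho\le1-\mu$; it stays bounded as $\mu\to0$. The fields $W=Ve_\theta$ and $N=n\,(e_\varrho\otimes e_\theta+e_\theta\otimes e_\varrho)$ are supported in the ring $\{1-\mu<\varrho<1\}$, which is our set $E$. They satisfy
\[\dive W=0,\qquad\dive(W\otimes W-p\Id)=0,\qquad\dive N=W.\]
Put $w=a\kappa'(\omega s)W$, $\Theta=\kappa'(\omega s)^2p$ and $\Sigma_0=-a\omega\kappa''(\omega s)N$. Then
\begin{equation}\label{w}
\partial_sw+\dive(w\otimes w-\Theta M+\Sigma_0)=0,\qquad\norm{\Sigma_0}_1\le C_m\,\omega\mu^{3/2}=C_m\mu^{1/4}.
\end{equation}
The field $w\otimes w-\Theta M$ is divergence-free with compact support, so its integral vanishes. Since $1/18\le\det L\le1/9$, we obtain (a) and the bound on $\abs{E}$.

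\emph{The flow.} The flow $\phi_s$ of $w$ rotates the circle of radius $\varrho$ by the angle
\[\alpha=a\,\omega^{-1}\kappa(\omega s)V(\varrho)/\varrho.\]
It is the identity outside $E$ and for $s$ near $0$ and $1/\omega$. Moreover $\abs{D\phi-\Id}\le C_m\omega^{-1}\mu^{-3/2}=C_m\mu^{-1/4}$. Set $v=\phi_*u-u$ and $h=\phi_*b-b$. These are divergence-free and supported in $E$, and so have zero mean. By Lemma \ref{push}, \eqref{ind} is preserved. Writing $u=\bar u+(u-\bar u)$, and likewise for $b$, gives the first two estimates in (c).

\emph{The stress.} We write $\partial_sv$ as a divergence, treating $\bar u$ and $u-\bar u$ separately. Let $\bar u=\nabla^\perp\ell$ with $\ell$ linear. Then $\partial_s(\phi_*\bar u-\bar u)=\nabla^\perp g$, where $g=\partial_s(\ell\circ\phi^{-1})$ has zero mean and $\abs{g}\le\abs{\bar u}\abs{w}$. Put $\Sigma_1=-\mathcal Gg$. Then
\[\norm{\Sigma_1}_1\le C\abs{\bar u}\norm{w}_{3/2}\le C_m\mu^{1/6}\abs{\bar u}.\]

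The pair $(\tilde u,\tilde S)=(u-\bar u,S-\bar S)$ solves $\partial_s\tilde u+\dive\tilde S=0$. Let $\tilde v=\phi_*\tilde u-\tilde u$. Lemma \ref{push} gives
\begin{equation}\label{f}
\partial_s\tilde v+\dive(\tilde S^\phi-\tilde S)=f,
\end{equation}
where all three fields are supported in $E$, and $\|\tilde S^\phi-\tilde S\|_1+\norm{f}_1\le C_{m,\mu}(\norm{\tilde u}_1+\|\tilde S\|_1)$. We have $\int\tilde v=0$, and a change of variables gives
\[\int y^\perp\cdot\tilde v\,dy=\int\abs{y}^2\nabla\alpha\cdot\tilde u\,dy=0,\]
because $\abs{y}^2\nabla\alpha$ is the gradient of a radial function in $C_c^\infty(\D)$. As $\tilde S^\phi-\tilde S$ is symmetric, \eqref{f} now yields $\int f=0$ and $\int y^\perp\cdot f=0$ for a.e.\ $s$. Put $\Sigma_2=\tilde S^\phi-\tilde S-\mathcal Af$.

Then $\partial_sv+\dive(\Sigma_1+\Sigma_2)=0$. Together with \eqref{w}, this proves the lemma with $\Sigma=\Sigma_0+\Sigma_1+\Sigma_2$. Every operation used preserves continuity in time.
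\end{proof}

\subsection{Reduction of the defect}\label{s:step}
Let $c=1/100$, and let $\norm{\cdot}_*$ denote the norm of the dual of $C^1(\T^2)$. Recall $R$ and $\E$ from \eqref{E}.

\begin{prop}\label{step}
Let $(u,b,S)$ be a subsolution on an open interval $I$, and let $I'\Subset I$ be an open interval. Let $\chi\in C_c(I';[0,1])$, $0\le\gamma\in C(I)$ and $\delta>0$. There are a subsolution $(u',b',S')$, equal to $(u,b,S)$ for $t\notin I'$, and a function $d\ge0$, vanishing outside $I'$, with $\int d\,dt\le\delta$, such that for a.e.\ $t$
\begin{gather}
\norm{R'}_1\le(1-c\chi)\norm{R}_1+d,\label{a}\\
2c\chi\gamma-d\le\E'-\E\le2\chi\gamma+d,\label{b}\\
\norm{u'-u}_2^2+\norm{S'-S}_1\le C\chi(\norm{R}_1+\gamma)+d,\label{c}\\
\norm{b'-b}_2^2+\norm{u'-u}_1+\norm{S'-S}_*\le d.\label{d}
\end{gather}
Here $C$ is an absolute constant. The set where $(u',b')\ne(u,b)$ has measure at most $\delta$. If $(u,b,S)$ is continuous, then so is $(u',b',S')$, and in addition $d\le\delta$ and the inequalities hold for every $t$.
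\end{prop}

\begin{proof}
We measure functions of time in $X=L^1(I')$, and in the continuous case in the supremum norm. Let $\tilde R$ be a space-time mollification of $R$ for which $\|R-\tilde R\|_1$ is as small in $X$ as we wish. The continuous field
\[M=\chi\big(\tilde R+(2|\tilde R|+\gamma)\Id\big)\]
has eigenvalues $\chi(2|\tilde R|+\gamma\pm|\tilde R|)$. So its values satisfy the hypothesis of Lemma \ref{ring}, with one constant $m$. With $\tilde R$ fixed, we write $o(1)$ for functions of $t$ that tend to zero in $X$ when first $r\to0$ and then $\mu\to0$.

We use shifted grids, as in \cite{DLS10}. Divide $\T^2$ into blocks of $2\times2$ squares of side $r$, and number the squares in each block by $i=0,1,2,3$. Over a square with number $i$ take the cells with $t_Z\in r\mu^{5/4}(\Z+i/4)$ that lie in $\T^2\times I'$. On each cell apply Lemma \ref{ring} with the matrix $M(x_Z,t_Z)$, and with $\bar u,\bar b,\bar S$ the averages over $Z$. This defines $(u',b',S')$, as well as global fields $w,v,h,\Theta,\Sigma$ and a union $E$ of rings with $\abs{E}\le\mu$.

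For small $r$ and $t\in\supp\chi$, one square in each block has $(t-t_Z)/\abs{J}\in[1/8,3/8]$. As $\pi/288>c$, Lemma \ref{ring}(a) gives
\begin{equation}\label{cover}
c\chi\le\chi\int\Theta\,dx\le\chi,\qquad\chi\int\Theta|\tilde R|\,dx\ge c\chi\|\tilde R\|_1-o(1).
\end{equation}
It also gives
\begin{equation}\label{wnorm}
\norm{w}_2^2=\chi\int\Theta\,(4|\tilde R|+2\gamma)\,dx+o(1),\qquad\norm{w\otimes w-\Theta M}_*=o(1).
\end{equation}

As $r\to0$, the quantities $\norm{u-\bar u}_2^2$, $\|b-\bar b\|_2^2$ and $\|S-\bar S\|_1$, computed over the cells, tend to zero in $X$. By Lemma \ref{ring}(b),(c), each of
\[\norm{v}_2^2,\qquad\norm{h}_2^2,\qquad\norm{\Sigma}_1,\qquad\norm{w}_1,\qquad\norm{u1_E}_2^2\]
is therefore $o(1)$; for the last one use $\norm{u1_E}_2\le\mu^{1/2}\norm{\bar u}_2+\norm{u-\bar u}_2$. Since $\norm{w}_2^2\le2m$, the Cauchy--Schwarz inequality shows that the $L^1$ norms of $u\otimes v$, $w\otimes v$, $w\otimes u$ and $b\otimes h$ are $o(1)$ as well. Consequently,
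\[\|R'-(R-\chi\Theta\tilde R)\|_1=o(1),\qquad\norm{u'}_2^2+\norm{b'}_2^2=\norm{u}_2^2+\norm{b}_2^2+\norm{w}_2^2+o(1).\]
Up to errors bounded by $C\|R-\tilde R\|_1+o(1)$, we thus have
\[\norm{R'}_1=\norm{R}_1-\chi\int\Theta|\tilde R|\,dx,\qquad\E'-\E=2\chi\gamma\int\Theta\,dx.\]
With \eqref{cover} and \eqref{wnorm} this proves \eqref{a}--\eqref{d}, with $d=C\|R-\tilde R\|_1+o(1)$ on $I'$. It remains to choose $\tilde R$, $\mu$ and $r$, in this order.
\end{proof}

\subsection{The iteration}\label{s:iter}
\begin{proof}[Proof of Theorems \ref{relax} and \ref{cont}]
Limits as in Theorem \ref{relax} are subsolutions by Lemma \ref{rigid}. We construct the solutions of both theorems at once, with $I=\,]0,T[$ in Theorem \ref{relax}.

Exhaust $I$ by compact intervals $I_n\subset\operatorname{int}I_{n+1}$. Take $\chi_n\in C_c(\operatorname{int}I_{n+1};[0,1])$ with $\chi_n=1$ on $I_n$. Starting from the given subsolution, define subsolutions $(u_n,b_n,S_n)$, $n\ge0$, by Proposition \ref{step} with the data $\operatorname{int}I_{n+1}$, $\chi_n$, $\gamma_n=g_n/4$ and $\delta_n$, chosen as follows.
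\begin{itemize}
\item For Theorem \ref{relax}, $g_n=0$ and $\delta_n=4^{-n-2}/j$.
\item For Theorem \ref{cont}, $g_n=e-\E_n$ and $\delta_n=4^{-n-2}\min_{I_{n+1}}\min\{1,\epsilon,\epsilon^2,e,g_n\}$.
\end{itemize}
In the second case \eqref{b} gives $g_n/2-d_n\le g_{n+1}\le(1-c\chi_n/2)g_n+d_n$, so $g_n$ stays positive. In both cases $\rho_n=\norm{R_n}_1+g_n$ satisfies
\begin{equation}\label{rec}
\rho_{n+1}\le(1-c\chi_n/2)\rho_n+2d_n.
\end{equation}

Let $d_\infty=(\sum_nd_n^{1/2})^2$. Taking square roots in \eqref{rec} and summing, we get
\[\sup_n\rho_n^{1/2}+\sum_n\chi_n\rho_n^{1/2}\le C(\rho_0+d_\infty)^{1/2}.\]
For fixed $t$, at most one of the numbers $\chi_n(t)$ lies in $]0,1[$, and eventually they equal $1$. Hence $\rho_n\to0$, and \eqref{c} gives
\begin{equation}\label{sum}
\Big(\sum_n\norm{u_{n+1}-u_n}_2\Big)^2+\sum_n\norm{S_{n+1}-S_n}_1\le C(\rho_0+d_\infty).
\end{equation}
By \eqref{d}, the sequence $b_n$ converges too. The limit $(u',b',S')$ satisfies
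\begin{equation}\label{close}
\max\{\norm{b'-b}_2^2,\ \norm{u'-u}_1,\ \norm{S'-S}_*\}\le d_\infty.
\end{equation}

In Theorem \ref{relax} we have $\rho_0\in L^1(I)$ and $\int d_\infty\,dt\le1/j$. By dominated convergence the sequence converges in $L^2\times L^2\times L^1$ in space-time. The limit is thus a subsolution with $R'=0$, that is, a weak solution. By \eqref{sum} its velocity is bounded in $L^2$ independently of $j$, so \eqref{close} gives the asserted convergence. The fields are changed on a set of measure at most $\sum_n\delta_n\le1/j$. Each step has compact support in time, so the weak formulation with Cauchy data holds for all $n$ and passes to the limit.

In Theorem \ref{cont}, \eqref{rec} shows that $\rho_n$ decays geometrically and uniformly on each $I_k$. The convergence is then locally uniform in time, and the limit is a continuous weak solution with energy $e$. The remaining estimates follow from \eqref{sum} and \eqref{close}, because $\rho_0\le e$ and $d_\infty\le\frac14\min\{\epsilon,\epsilon^2,e\}$.
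\end{proof}

\section{Proof of Theorem \ref{main}}
By Theorem \ref{cont}, it suffices to construct continuous subsolutions. We say that two functions in $W^{1,2}(\T^2)$ with the same mean are \emph{joined} if their skew gradients are the initial and final magnetic fields of a continuous subsolution on $[0,1]$. By \eqref{time} we may run this subsolution on an arbitrarily short interval, with $u=0$ and $S=0$ near the ends, without enlarging the range of $b$. In particular, being joined is an equivalence relation.

If $\Psi\in C([0,1];W^{1,2})$ solves \eqref{transp} with $u=\nabla^\perp\Phi$ and $\Phi\in C^1([0,1];W^{1,2})$, then $\Psi(0)$ and $\Psi(1)$ are joined: take $S=-\mathcal T\partial_tu$.

\subsection{Reconnection of terraced functions}
\begin{defin}\label{terr}
A non-constant Lipschitz function $\Psi$ on $\T^2$ is \emph{terraced} if there are finitely many disjoint, smoothly embedded closed annuli, called \emph{ramps}, with the following properties. On each component of their complement, called a \emph{terrace}, $\Psi$ is constant; let $h_0<\dots<h_m$ be the values so obtained. On each ramp, $\Psi$ is smooth up to the boundary without critical points, and it equals $h_{k-1}$ on one boundary circle and $h_k$ on the other for some $k$. We then speak of a \emph{$k$-ramp}.
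\end{defin}

The levels $h_k$ are the atoms of the distribution, so equimeasurable terraced functions have the same levels.

\begin{lem}\label{band}
Let $\Psi$ be terraced. Let $\Gamma$ be a smooth simple arc across a terrace $P$, ending transversally on two $k$-ramps, which may coincide. Then $\Psi$ is joined to a terraced function whose level curves at heights between $h_{k-1}$ and $h_k$ arise by band surgery along $\Gamma$. That is, $P$ is cut along $\Gamma$, and a strip along $\Gamma$ is attached to the terraces on the far side of the ramps.
\end{lem}

\begin{proof}
Prolong $\Gamma$ at both ends across the ramps, transversally to the level curves, and a little further. Near the prolonged arc choose a smooth function $Y$, with nonzero derivative along the arc, such that the ramps are given there by $1\le\abs{Y}\le2$ and $\Psi$ is a function of $\abs{Y}$. To do so, take $Y$ affine in $\Psi$ near each of the two crossings and extend it smoothly. Let $X$ be a large multiple of the time along the flow of $\nabla^\perp Y$ from the arc. Then $z=X+iY$ is a chart with constant Jacobian onto a rectangle, which we may take to be $U=\,]-1,1[\,\times\,]-3,3[$.

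The map $\Xi(z)=z^2/\abs{z}$ is Lipschitz and has Jacobian $2$. It is a double cover, branched at $0$, that identifies $z$ with $-z$. Hence $\Psi=\psi\circ\Xi$ in $U$, where $\psi$ is Lipschitz on the star-shaped domain $\Xi(U)$. The function $\psi$ has a single ramp, which crosses $\Xi(U)$ and separates $0$ from $-5/2$.

Choose $H\in C_c^\infty(\Xi(U))$ whose Hamiltonian flow $\phi_t$ carries $-5/2$ to $0$ in unit time. Set $\Psi_t=\psi\circ\phi_t^{-1}\circ\Xi$ in $U$ and $\Psi_t=\Psi$ elsewhere. Then $\Psi_t$ is continuous in $t$ with values in $W^{1,2}$. All Jacobians are constant, so by the chain rule $\Psi_t$ solves \eqref{transp} with $u$ a constant multiple of $\nabla^\perp(H\circ\Xi)$.

At $t=1$ the branch point lies in a terrace again, so $\Psi_1$ is terraced. It now lies on the other side of the ramp of $\psi\circ\phi_1^{-1}$. The side that contains the branch point has a connected preimage in $U$, while the preimage of the other side has two components. The two sides have exchanged roles, which is the asserted surgery.
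\end{proof}

\begin{prop}\label{join}
Any two equimeasurable terraced functions are joined.
\end{prop}

\begin{proof}
\emph{Step 1: one ramp per level.} If a terrace borders two different $k$-ramps, Lemma \ref{band} merges them and lowers the number of ramps. After finitely many such moves, each terrace has at most one ramp leading up and at most one leading down. Since $\T^2$ is connected, there is then exactly one terrace $P_k$ at each level $h_k$, and exactly one $k$-ramp for $1\le k\le m$.

\emph{Step 2: moving the handle.} Every ramp now separates $\T^2$. So one terrace $P_j$ has genus one and the others are planar. If $j>0$, apply Lemma \ref{band} to an arc in $P_j$ that has both ends on the $j$-ramp and does not separate $P_j$. This makes $P_j$ planar and splits the $j$-ramp into two. Merge these two along a second arc in $P_j$. There is again one ramp per level, $P_j$ is planar, and the only other terrace affected is $P_{j-1}$, which must now have genus one. By repeating this we reach $j=0$. Then the closure of $\{\Psi>h_0\}$ is a disc in which the ramps are nested.

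\emph{Step 3: Moser's argument.} Let $\Psi^0$ and $\Psi^1$ be equimeasurable and of this last form, with discs $B^0$ and $B^1$. There is an orientation-preserving diffeomorphism $f\colon B^0\to B^1$ with $\Psi^1\circ f=\Psi^0$: use an angle and $\Psi^i$ as coordinates on the ramps, and interpolate over the terraces. By the disc theorem \cite[Chapter 8]{Hir}, $f$ extends to a diffeomorphism of $\T^2$ isotopic to the identity.

Let $\omega$ be the area form, and write $f^*\omega-\omega=d\alpha$. By Stokes' theorem and equimeasurability, $\alpha$ has zero integral over each level circle in each ramp of $\Psi^0$. After subtracting an exact form, we may assume that $\alpha$ vanishes on the tangents to these circles. The vector fields $X_s$ given by $\iota_{X_s}(\omega+s\,d\alpha)=-\alpha$ are then tangent to the circles. Their time-one flow $g$ therefore preserves $\Psi^0$, and $g^*f^*\omega=\omega$, as in \cite{Mos}. So $F=f\circ g$ preserves area and $\Psi^1\circ F=\Psi^0$.

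Moser's argument with a parameter turns an isotopy from the identity to $F$ into a smooth isotopy $F_t$ of area-preserving maps. Near the disc $F_t(B^0)$, the velocity of $F_t$ has a stream function that is smooth in $(x,t)$. Cut it off outside the disc to get $\Phi\in C^\infty(\T^2\times[0,1])$. The function $\Psi^0\circ F_t^{-1}$ is constant outside the disc, so it solves \eqref{transp} with $u=\nabla^\perp\Phi$.
\end{proof}

\subsection{Approximation by equimeasurable terraced functions}
Arbitrary smooth approximations will not do here, because rearrangement is discontinuous in $W^{1,2}$, as Almgren and Lieb showed \cite{AL}. We make a particular choice.

\begin{lem}\label{morse}
Let $\Psi\in W^{1,2}\cap L^\infty(\T^2)$ have nondecreasing rearrangement $q\colon[0,1]\to\R$. Then $q$ is absolutely continuous, and there are Morse functions $\Psi_n\to\Psi$ in $W^{1,2}$ whose rearrangements satisfy $q_n\to q$ in $W^{1,1}(0,1)$.
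\end{lem}

\begin{proof}
For $0<s<s'<1$, the coarea formula and the isoperimetric inequality give
\[\min\{s,1-s'\}^{1/2}\,(q(s')-q(s))\le C\int_{\{q(s)<\Psi<q(s')\}}\abs{\nabla\Psi}\,dx.\]
The set on the right has measure at most $s'-s$, and disjoint intervals give disjoint sets. So the bounded monotone function $q$ is absolutely continuous. Let $\rho$ be the density of the absolutely continuous part of the distribution of $\Psi$. Then $\rho(q(s))=1/q'(s)$ for a.e.\ $s$ with $q'(s)>0$, and so
\begin{equation}\label{hell}
\int_\R\sqrt\rho\,dh=\int_0^1\sqrt{q'}\,ds.
\end{equation}
In what follows, $\varphi$ ranges over the continuous functions on $\R$ with $\abs{\varphi}\le1$, and $F'=\varphi$.

\emph{Step 1.} We recall a lemma of Davydov (see \cite{DLSm}): if $f_n\to f$ in $W^{1,1}(\T^2)$ and $\nabla f\ne0$ a.e.\ on a set $G$, then
\begin{equation}\label{dav}
\sup_\varphi\Big|\int_G\big(\varphi(f_n)-\varphi(f)\big)\,dx\Big|\to0.
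\end{equation}
Indeed, for a smooth field $\zeta$ we have $\int\varphi(f_n)\nabla f_n\cdot\zeta=-\int F(f_n)\dive\zeta$, and likewise for $f$. Hence $\int(\varphi(f_n)-\varphi(f))\nabla f\cdot\zeta\to0$ uniformly in $\varphi$. It remains to note that $1_G$ is an $L^1$ limit of functions of the form $\nabla f\cdot\zeta$.

\emph{Step 2.} Let $N=\{\partial_1\Psi=0\}$. For $\eta>0$ and integers $\lambda\ge1$ set
\[\Psi_{\eta,\lambda}=\Psi+\eta\lambda^{-1}\operatorname{dist}(\lambda x_1,\Z).\]
Let $\nu$ be the uniform probability measure on $[0,\eta/(2\lambda)]$, and put $\varphi_\nu(h)=\int\varphi(h+s)\,d\nu(s)$. Cut each horizontal circle into the $2\lambda$ segments $J$ on which the added term is affine, with slope $\pm\eta$.

On almost every circle, $\int_J\varphi(\Psi_{\eta,\lambda})(\partial_1\Psi\pm\eta)\,dx_1$ is the increment of $F(\Psi_{\eta,\lambda})$ over $J$. For every $x\in J$, this increment differs by at most $\int_J\abs{\partial_1\Psi}$ from
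\[\pm\big[F(\Psi(x)+\eta/(2\lambda))-F(\Psi(x))\big]=\pm\eta\abs{J}\varphi_\nu(\Psi(x)).\]
Averaging over $x$, we find $|\int_J(\varphi(\Psi_{\eta,\lambda})-\varphi_\nu(\Psi))|\le2\eta^{-1}\int_J\abs{\partial_1\Psi}$. Let $a_\lambda$ be the function equal on each segment to the average of $1_N$ over it. Then
\begin{equation}\label{crit}
\Big|\int_N\big(\varphi(\Psi_{\eta,\lambda})-\varphi_\nu(\Psi)\big)dx\Big|\le2\norm{a_\lambda-1_N}_1+\frac2\eta\int a_\lambda\abs{\partial_1\Psi}\,dx.
\end{equation}
The right-hand side tends to zero as $\lambda\to\infty$, because $a_\lambda\to1_N$ boundedly and in measure.

\emph{Step 3.} Take $\eta=1/n$, and $\lambda$ so large that \eqref{crit} is at most $1/n$; call the corresponding measure $\nu_n$. Let $\Psi_n$ be a Morse function with values in $[q(0)-2/n,q(1)+2/n]$ that is within $1/n$ of $\Psi_{\eta,\lambda}$ in $W^{1,2}$. Since $\abs{\partial_1\Psi_{\eta,\lambda}}=\eta$ on $N$, by \eqref{dav} we may also require $|\int_N(\varphi(\Psi_n)-\varphi(\Psi_{\eta,\lambda}))|\le1/n$ for all $\varphi$.

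Then $\Psi_n\to\Psi$ in $W^{1,2}$, so \eqref{dav} also applies with $f=\Psi$ and $G=N^c$. Thus, up to an error that tends to zero in total variation, the distribution $\rho_n\,dh$ of $\Psi_n$ equals
\[\Psi_\#(1_N\,dx)*\nu_n+\Psi_\#(1_{N^c}\,dx).\]
Convolution with $\nu_n$ converges strongly on $L^1$, so $\int(\rho-\rho_n)_+\,dh\to0$. By \eqref{hell}, $z_n=\sqrt{q_n'}$ satisfies $\liminf\int z_n\ge\int\sqrt{q'}$. We also have $\limsup\int z_n^2\le q(1)-q(0)=\int q'$.

Rearrangement is a contraction in $L^2$, so the monotone functions $q_n$ converge to $q$ pointwise in $]0,1[$. Any weak $L^2$ limit $z$ of a subsequence of $z_n$ therefore satisfies $\int_s^{s'}z^2\le q(s')-q(s)$, that is, $z\le\sqrt{q'}$. Comparing integrals gives $z=\sqrt{q'}$. The bound on the norms makes the convergence strong, and so $q_n'\to q'$ in $L^1$.
\end{proof}

\begin{prop}\label{dense}
Let $\Psi^1,\dots,\Psi^k\in W^{1,2}(\T^2)$ be equimeasurable and non-constant. Then there are equimeasurable terraced functions $\tilde\Psi^1,\dots,\tilde\Psi^k$ arbitrarily close to them in $W^{1,2}$.
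\end{prop}

\begin{proof}
After truncating at common large heights, we may assume that the functions are bounded. Let $q$ be their common rearrangement, and take $\Psi^i_n$ and $q^i_n$ from Lemma \ref{morse}. The function $\theta^i_n=(q^i_n)^{-1}\circ\Psi^i_n$ is uniformly distributed on $[0,1]$. It is smooth and has no critical points away from the preimage of a finite set $C_n\subset[0,1]$. We take $C_n$ to be the same for all $i$ and to contain $0$ and $1$. Off $C_n$ the derivatives $(q^i_n)'$ are continuous and positive.

Choose a step function $g_n$ with $0\le g_n\le\min_i(q^i_n)'$ that is within $1/n$ of this minimum in $L^1$. We require that it be a positive constant on each of finitely many disjoint closed intervals avoiding $C_n$, and zero elsewhere. Then $G_n(s)=q(0)+\int_0^sg_n$ tends to $q$ uniformly.

The functions $G_n\circ\theta^i_n$, $i=1,\dots,k$, are terraced and equimeasurable. They satisfy
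\[\|G_n\circ\theta^i_n-\Psi^i_n\|_\infty=\|G_n-q^i_n\|_\infty\to0,\qquad|\nabla(G_n\circ\theta^i_n)|\le|\nabla\Psi^i_n|.\]
So they converge weakly to $\Psi^i$ in $W^{1,2}$, and the upper limit of their norms is at most the norm of $\Psi^i$. Hence they converge strongly.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{main}]
Clearly (iii) implies (ii). If (ii) holds, a subsequence of the stream functions converges in $L^2(\T^2)$ at a.e.\ time, and (i) follows from Lemma \ref{rigid}.

Assume (i) and $b\not\equiv0$. Approximate $\Psi$ in $L^2(0,T;W^{1,2})$ by a step function of time whose values $\Psi(\cdot,t_1),\dots,\Psi(\cdot,t_k)$ are equimeasurable. By Proposition \ref{dense}, we may replace these values by equimeasurable terraced functions. By Proposition \ref{join}, consecutive values are joined.

Insert the joining subsolutions in short intervals around the jump times, and let $u=0$ and $S=0$ at all other times. During the transitions, $\norm{b(t)}_2$ is bounded independently of their length. We thus obtain a continuous subsolution on $\R$, with $\E$ bounded, whose magnetic field is as close to $b$ in $L^2(\T^2\times]0,T[)$ as we wish. Theorem \ref{cont}, with a constant $e>\sup\E$ and a small constant $\epsilon$, gives (iii).
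\end{proof}

\section{Theorem \ref{cauchy} and the Cauchy problem}
\subsection{Bringing the fluid to rest}
A rough velocity must be switched off quickly enough to keep $b$ in $L^2$, but slowly enough to keep the stress in $L^1$. We remove one wavelet at a time. The weighted ordering of the coefficients is in the spirit of \cite{CDDD}.

\begin{lem}\label{rest}
For all $u_0,b_0\in L^2_\sigma$ and $T>0$ there is a continuous subsolution on $[0,T]$ with $(u,b)(0)=(u_0,b_0)$ and $(u,b,S)=(0,b_0,0)$ near $T$.
\end{lem}

\begin{proof}
We use periodised tensor-product Daubechies wavelets of class $C^3$ \cite{Mey}. Each $\psi_Q$ is the periodisation of a translate of $\psi(\cdot/\ell_Q)$, where $\ell_Q\le1$ is dyadic and $\psi$ is one of three compactly supported generators. The stream function of $u_0$ has an expansion $\sum_Qc_Q\psi_Q$ that converges unconditionally in $W^{1,2}$, and $\sum_Qc_Q^2<\infty$. Each generator is the divergence of a compactly supported field. So \eqref{M} gives symmetric fields $\sigma_Q$ with
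\[\nabla^\perp\psi_Q=\dive\sigma_Q,\qquad\norm{\sigma_Q}_1\le C\ell_Q^2,\qquad\|D^2\psi_Q\|_\infty\le C\ell_Q^{-2}.\]

Write $Q'\succ Q$ if $\ell_{Q'}\ge\ell_Q$ and the two supports meet, and set
\[\omega_Q=\ell_Q^{-1/2}+\sum_{Q'\succ Q}\abs{c_{Q'}}\ell_{Q'}^{-2}.\]
Each generation contributes a bounded number of terms to this sum. By Cauchy--Schwarz,
\[\ell_Q^4\omega_Q^2\le C\ell_Q^3+C\sum_{Q'\succ Q}(\ell_Q/\ell_{Q'})^3c_{Q'}^2.\]
For given $Q'$ there are at most $C4^j$ indices $Q\prec Q'$ with $\ell_Q=2^{-j}\ell_{Q'}$. Hence $\sum_Q\ell_Q^4\omega_Q^2<\infty$.

Since $\omega_Q\to\infty$, we can number the wavelets so that $\omega_1\le\omega_2\le\cdots$. Choose $k_n\to\infty$, $k_n>0$, with $\sum k_n\ell_n^4\omega_n^2<\infty$. Put $\tau_n=k_n\ell_n^4\omega_n$ and $t_n=\sum_{j\ge n}\tau_j$. Let $\chi_n$ be smooth and monotone, equal to $1$ for $t\le t_{n+1}$ and to $0$ for $t\ge t_n$, with $\abs{\chi_n'}\le2/\tau_n$. Define
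\[u=\sum_n\chi_n(t)c_n\nabla^\perp\psi_n,\qquad S=-\sum_n\chi_n'(t)c_n\sigma_n.\]
Then $\partial_tu+\dive S=0$, $u\in C([0,\infty[;L^2_\sigma)$ and $u(0)=u_0$.

Let $t\in[t_{n+1},t_n]$. Only one term of $S$ is nonzero, so $\norm{S(t)}_1\le C\abs{c_n}\ell_n^2/\tau_n\le C/k_n$. Thus $S$ is continuous in $L^1$ up to $t=0$. Only the first $n$ terms of $u$ are nonzero. Given $x$, choose among them one of the finest generation whose support contains $x$, say the $j$-th. The definition of $\omega_j$ gives $\abs{Du(x,t)}\le C\omega_j\le C\omega_n$. Therefore
\[\int_0^\infty\norm{Du(t)}_\infty\,dt\le C\sum_n\tau_n\omega_n<\infty.\]

It follows that $u$ has a flow $\phi_t$ of area-preserving $C^1$ diffeomorphisms, continuous in $t$ in the $C^1$ norm. With $b=(\phi_t)_*b_0$ we obtain a continuous subsolution on $[0,\infty[$. Finally, apply \eqref{time} with $0\le\tau\in C_c^\infty([0,T[)$ such that $\tau(0)=0$ and $\tau'(0)=1$.
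\end{proof}

\subsection{Proofs of Theorem \ref{cauchy} and Corollary \ref{inv}}
\begin{proof}[Proof of Theorem \ref{cauchy}]
(a) Use Lemma \ref{rest} on $[0,1]$. On $[1,2]$ transport $b_0$ along a smooth Hamiltonian flow to a field $b_\infty$, starting and ending at rest. Stay at rest for $t\ge2$. If $b_0\neq0$, its stream function is moved by some such flow, so infinitely many different fields $b_\infty$ occur.

Apply Theorem \ref{cont} on $]0,\infty[$, with a large constant $e$ and $\epsilon(t)=\min\{t,1/t\}$. The resulting solution is bounded in $L^2$ and its pressure is bounded in $L^1$. As $t\to0$, we have $u'(t)\rightharpoonup u_0$ and $b'(t)\to b_0$. So it lies in the energy space and solves the Cauchy problem. Since $b'(t)\to b_\infty$ as $t\to\infty$, different choices of $b_\infty$ give different magnetic fields.

(b) Pass from $(u_0,b_0)$ to $(0,b_0)$ by Lemma \ref{rest}, and on to $(0,b_1)$ by Proposition \ref{join}. Then pass to $(u_1,b_1)$ by Lemma \ref{rest} for $(-u_1,b_1)$, with time reversed as in \eqref{time}. Apply Theorem \ref{cont} on $]0,T[$ with $\epsilon(t)=t(T-t)$ and a large constant $e$.
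\end{proof}

\begin{proof}[Proof of Corollary \ref{inv}]
Functionals of the distribution are conserved by Lemma \ref{rigid}. Conversely, let $\mathcal F$ be continuous and conserved, and let $b_0,b_1$ have equimeasurable stream functions. If these are terraced, Theorem \ref{cauchy}(b) gives $\mathcal F(u_0,b_0)=\mathcal F(u_1,b_1)$ for all $u_0,u_1$. The same identity for all nonzero $b_0,b_1$ follows from Proposition \ref{dense} and continuity, and for $b_0=b_1=0$ from continuity once more.
\end{proof}

\begin{rem}
The energy of the solutions in Theorem \ref{cauchy}(a) jumps up at $t=0$. Conservation of energy does not, however, restore the uniqueness of $b$. Take two continuous subsolutions on $\R$ that equal $(0,b_0,0)$ for $t\le1$ and come to rest at different magnetic fields. Run the iteration of \S\ref{s:iter} for both, with the same constant $e$ and the same small parameters. The output of Proposition \ref{step} at time $t$ depends only on the input at times within $r$ plus the mollification radius of $t$. If these lengths sum to less than $1$, the two solutions agree for $t\le0$. They lie in $C(\R;L^2_\sigma)$, have constant energy and, for small $\epsilon$, have different magnetic fields at large times. Their common magnetic field at $t=0$ is arbitrarily close in $L^2$ to any prescribed $b_0\ne0$.
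\end{rem}

\begin{thebibliography}{99}
\bibitem{AL} F. J. Almgren and E. H. Lieb, \emph{Symmetric decreasing rearrangement is sometimes continuous}, J. Amer. Math. Soc. 2 (1989).
\bibitem{BBV} R. Beekie, T. Buckmaster and V. Vicol, \emph{Weak solutions of ideal MHD which do not conserve magnetic helicity}, Ann. PDE 6 (2020).
\bibitem{BCK} E. Bru\`e, M. Colombo and A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.
\bibitem{BV} T. Buckmaster and V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. 189 (2019).
\bibitem{CKS} R. E. Caflisch, I. Klapper and G. Steele, \emph{Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD}, Comm. Math. Phys. 184 (1997).
\bibitem{CDDD} A. Cohen, W. Dahmen, I. Daubechies and R. DeVore, \emph{Harmonic analysis of the space BV}, Rev. Mat. Iberoam. 19 (2003).
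\bibitem{DLSm} Yu. A. Davydov, M. A. Lifshits and N. V. Smorodina, \emph{Local properties of distributions of stochastic functionals}, Amer. Math. Soc., 1998.
\bibitem{DLS09} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).
\bibitem{DLS10} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{DFLM} G. Del Nin, D. Faraco, S. Lindberg and F. Mengual, \emph{Turbulent dynamos on bounded domains and their generalization to the geometric transport equation}, arXiv:2605.20451.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as and D. Peralta-Salas, \emph{H\"older continuous dissipative solutions of ideal MHD with nonzero helicity}, arXiv:2507.23749.
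\bibitem{FL} D. Faraco and S. Lindberg, \emph{Magnetic helicity and subsolutions in ideal MHD}, arXiv:1801.04896.
\bibitem{FL20} D. Faraco and S. Lindberg, \emph{Proof of Taylor's conjecture on magnetic helicity conservation}, Comm. Math. Phys. 373 (2020).
\bibitem{FLS21} D. Faraco, S. Lindberg and L. Sz\'ekelyhidi Jr., \emph{Bounded solutions of ideal MHD with compact support in space-time}, Arch. Ration. Mech. Anal. 239 (2021).
\bibitem{FLS24} D. Faraco, S. Lindberg and L. Sz\'ekelyhidi Jr., \emph{Magnetic helicity, weak solutions and relaxation of ideal MHD}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{Gal} G. P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations}, 2nd ed., Springer, 2011.
\bibitem{GS} M. Giardi and L. Sz\'ekelyhidi Jr., \emph{Onsager's conjecture for ideal magnetohydrodynamics}, arXiv:2609.19506.
\bibitem{Hir} M. W. Hirsch, \emph{Differential topology}, Springer, 1976.
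\bibitem{IO} P. Isett and S.-J. Oh, \emph{On nonperiodic Euler flows with H\"older regularity}, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem{Mey} Y. Meyer, \emph{Wavelets and operators}, Cambridge Univ. Press, 1992.
\bibitem{MNY25} C. Miao, Y. Nie and W. Ye, \emph{On Onsager-type conjecture for the Els\"asser energies of the ideal MHD equations}, arXiv:2504.06071.
\bibitem{MNY26} C. Miao, Y. Nie and W. Ye, \emph{Sharp non-uniqueness of weak solutions to 2D magnetohydrodynamic equations}, arXiv:2605.25097.
\bibitem{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).
\bibitem{MS} S. M\"uller and V. \v{S}ver\'ak, \emph{Convex integration with constraints and applications to phase transitions and partial differential equations}, J. Eur. Math. Soc. 1 (1999).
\bibitem{Pet} H. E. Petschek, \emph{Magnetic field annihilation}, in: The physics of solar flares, NASA SP-50, 1964.
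\bibitem{Sim} J. Simon, \emph{Compact sets in the space $L^p(0,T;B)$}, Ann. Mat. Pura Appl. 146 (1987).
\bibitem{Wie} E. Wiedemann, \emph{Existence of weak solutions for the incompressible Euler equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).
\end{thebibliography}

\end{document}
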